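\documentclass[aps,prb,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\begin{document}

\title{$S(k)$ for the Spin-1 Haldane Chain: Proof of the Square Root Lorentzian Singularity and of the Magnon Pole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The structure function of the $s=1$ Heisenberg antiferromagnetic chain is analyzed rigorously on the lattice. The ground state correlations are proved to decay as $(-1)^rAr^{-1/2}e^{-r/\xi}[1+O(1/r)]$ with $A>0$, so that $S(k)$ has the square root Lorentzian singularity of the nonlinear $\sigma$ model. Below the two-particle threshold, $S(k,\omega)$ consists only of sharp peaks with analytic dispersion. At $k=\pi$ there is an isolated peak at the triplet gap, and the dispersion through it has nonzero curvature. The only numerical input is the partition function estimate from the recent proof of the Haldane gap. The results extend to the transverse structure function at the easy-plane anisotropies for which that estimate is known.
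\end{abstract}
\maketitle

Haldane's mapping of integer-spin chains onto the nonlinear $\sigma$ (NL$\sigma$) model~\cite{haldane} predicts more than a gap. The lowest excitation should be a sharp magnon at wave-vector $\pi$. Near that point the equal time structure function should have the square root Lorentzian (SRL) form
\begin{equation}
S(k)\approx\frac{g/2}{\sqrt{(k-\pi)^2+\xi^{-2}}},
\label{srl}
\end{equation}
which in real space is the Ornstein-Zernike law $r^{-1/2}e^{-r/\xi}$. For $s=1$, S\o rensen and Affleck~\cite{sa} found that Eq.~(\ref{srl}) fits density matrix renormalization group data for $k\geq0.8\pi$, with $\xi=6.03(1)$ and $g\approx1.28$. They also found agreement with a two-magnon continuum near $k=0$ and with neutron data on NENP. Other numerical work~\cite{white} and the exact multi-magnon form factors of the field theory~\cite{balog} support and refine this picture. The mapping is controlled only at large $s$, however, and a fit cannot establish a singularity.

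Recently the $s=1$ gap was proved by OpenAI~\cite{openai}, with computer assistance. Lu improved the bound~\cite{lu}, Grover extended the method~\cite{grover}, Tasaki proved convergence and uniqueness of the translation invariant ground state~\cite{tasaki}, and Richards-Smith treated a finite anisotropy~\cite{rs}. A gap gives an exponential upper bound on correlations~\cite{cluster}. It gives neither the exponent $1/2$ nor a particle: the valence bond chain has purely exponential correlations~\cite{aklt}, and the ordered transverse field Ising chain has a continuum starting at its gap. Isolated bands have been constructed at weak coupling~\cite{yarotsky} and are assumed in the general theory of excitations~\cite{assume}. The Ornstein-Zernike law is a theorem for classical and strong-field quantum Ising models~\cite{oz}, and its relation to transfer matrix spectra is discussed in Ref.~\cite{zauner}. To our knowledge neither property has been proved for the Heisenberg chain.

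Here we prove both. Consider
\begin{equation}
H=\sum_j\{{\bf S}_j\cdot{\bf S}_{j+1}+D(S_j^z)^2\}
\label{ham}
\end{equation}
on rings of even length $L\to\infty$, with $D=0$ until further notice. Let $S(k)$ and $S(k,\omega)$ be the structure functions of $S^x$, and let $\gamma>0$ be the lower limit of the gaps of the rings. Our results are as follows.

(I) {\it There are constants $A>0$ and $0<\xi<\infty$ such that}
\begin{equation}
\langle S^x_0S^x_r\rangle=(-1)^rA\,\frac{e^{-r/\xi}}{\sqrt r}\,[1+O(1/r)],\qquad r\to\infty .
\label{oz}
\end{equation}
{\it $S(k)$ is analytic for $|{\rm Im}\,k|<1/\xi$, and near $k=\pi\pm i/\xi$}
\begin{equation}
S(k)=\frac{g(k)/2}{\sqrt{(k-\pi)^2+\xi^{-2}}}+\text{analytic},
\label{sing}
\end{equation}
{\it where $g(k)$ is analytic and $g(\pi\pm i/\xi)=A\sqrt{8\pi/\xi}$.}

(II) {\it The lowest excitation energy with odd $S^z_{\rm tot}$ converges to a limit $\Delta$. Near every point $(k,\omega)$ with $\omega<\Delta+\gamma$,}
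\begin{equation}
S(k,\omega)=\sum_jZ_j(k)\,\delta[\omega-E_j(k)],
\label{peaks}
\end{equation}
{\it a finite sum with real analytic $E_j$ and $Z_j$. At $k=\pi$, and at no other $k$, there is a peak of positive weight at $\omega=\Delta$. Every branch through $(\pi,\Delta)$ obeys $E_j^2=\Delta^2+v_j^2(k-\pi)^2+O(|k-\pi|^3)$ with $v_j>0$.}

By the Lieb-Mattis theorem~\cite{lm}, $\Delta$ is the triplet gap. Numerically $\gamma=\Delta$, in which case Eq.~(\ref{peaks}) holds up to the two-magnon threshold $2\Delta$.

The main step is to show that the number of states below threshold grows only linearly with the size of the system. The idea that a restriction on the number of states underlies a particle interpretation goes back to Haag and Swieca~\cite{hs}. We obtain the count by comparing one large ring with two rings of half the size, and then convert it into analytic bands. Applied to the Hamiltonian this gives (II), and applied to the spatial transfer operator it gives (I). Below, $c$ and $C$ are positive constants independent of the size, which is always taken large.

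We begin with the transfer operator of Ref.~\cite{openai}, written in a basis with positive weights. After rotating every second spin by $\pi$ about the $z$ axis, $1-{\bf S}_j\cdot{\bf S}_{j+1}$ becomes
\begin{equation}
\sum_\alpha O_\alpha(j)O_{\bar\alpha}(j+1),\qquad
O_\pm=\frac{S^\pm}{\sqrt2},\quad O_{\uparrow,\downarrow}=\frac{1\pm S^z}{\sqrt2}.
\label{bond}
\end{equation}
The bar exchanges $+$ with $-$ and $\uparrow$ with $\downarrow$. Each $O_\alpha$ has nonnegative entries. We subtract $Le_0$ from $H$, where $e_0$ is the ground state energy per spin, and expand $e^{-\beta H}$ in the terms (\ref{bond}). Each bond then carries a history $\eta$, a finite set of events $(t,\alpha)$ with $0<t<\beta$. The square integrable functions of $\eta$ form the Fock space over $L^2([0,\beta];\mathbb C^4)$, which factorizes over time intervals. A site between two histories has the weight
\begin{equation}
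T(\eta,\eta')=e^{-\beta(1-e_0)}\,{\rm tr}\prod_{(t,\alpha)\in\bar\eta\cup\eta'}O_\alpha ,
\end{equation}
with the product ordered in time. This kernel is nonnegative and square integrable. It is symmetric because a spin flip turns $O_\alpha$ into $O_{\bar\alpha}$. The partition function is $Z(L,\beta)=\Tr e^{-\beta H}=\Tr T^L$.

Let $b_\alpha(t)$ be the Fock annihilation operators. Both $Tb^\dagger_\alpha(t)$ and $b_{\bar\alpha}(t)T$ equal $T$ with an extra $O_\alpha$ inserted at time $t$. For $\alpha=\pm$ we call this operator $T^\pm(t)$, so that $T^-=(T^+)^\dagger$.

We import one result, Proposition 4.3 of Ref.~\cite{openai} with the initial data verified there. For $L_j=60\cdot2^j$ and $\beta_j=(105/4)2^j$,
\begin{equation}
\frac{Z(2L_j,\beta_j)}{Z(L_j,\beta_j)^2},\ \
\frac{Z(2L_j,2\beta_j)}{Z(2L_j,\beta_j)^2}\ \geq\ 1-\frac{10}{79}\Big(\frac{79}{80}\Big)^{2^j}.
\label{purity}
\end{equation}
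Since $Z^{1/\beta}$ and $Z^{1/L}$ are $\ell^p$ norms, $(\ln Z)/L\beta$ is nonincreasing in $\beta$ and in even $L$, and its limit is zero. Summing the decrements bounded by Eq.~(\ref{purity}) gives
\begin{equation}
0\leq\ln Z(L,\beta)\leq CL\beta\,e^{-c\min(L,\beta)} .
\label{input}
\end{equation}

We treat the two directions together. In the {\it temporal} channel the transfer operator is $M=e^{-H}$, the width is $N=L$ and the depth is $n=\beta$. In the {\it spatial} channel $M=T$, $N=\beta$ and $n=L$. Widths are even integers. A tilde denotes the other channel, so $Z=\Tr M_N^n=\Tr\tilde M_n^N$. The coordinate along the width is $y$, and $\sum_y$ is an integral in the spatial channel.

Each channel has a conserved parity $\Gamma$. It is $(-1)^{S^z_{\rm tot}}$ in the temporal channel, and $-1$ to the number of $\pm$ events in the spatial one. We have $\Tr\Gamma M_N^n=\Tr(\tilde M_n^\Gamma)^N$, where the twisted operator is again self-adjoint. It is either $T$ with $(-1)^{S^z}$ inserted, or $e^{-H}$ with the sign of the transverse coupling reversed on one bond.

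Let $\lambda_i$ be the eigenvalues of $M_N$ and $p_i=\lambda_i^N$. By Eq.~(\ref{input}), both $\sum p_i$ and $\sum p_i^2$ are $1+O(e^{-cN})$. Since $\max p_i\geq\sum p_i^2/\sum p_i$, one eigenvalue has modulus $1+O(e^{-cN})$, and the others obey
\begin{equation}
{\sum_i}'|\lambda_i|^n\leq e^{-cn},\qquad n\geq N .
\label{gap}
\end{equation}
By Eq.~(\ref{input}) this sum is also $O(e^{-cN})$ for $n\geq N/32$. The leading eigenvector $\Omega$ is nonnegative and translation invariant. It is even, because $\Tr\Gamma M^n\geq0$ for even $n$. Hence $\Tr(\tilde M_n^\Gamma)^N=1+O(e^{-cn})$ for $N=n$ and $N=2n$, and the same argument gives Eq.~(\ref{gap}) for the twisted operators. We fix $\theta<1$ exceeding the moduli of the nonleading eigenvalues of $M_N/\|M_N\|$ at all large $N$. In the temporal channel any $\theta>e^{-\gamma}$ will do.

By an {\it insertion} we mean finitely many bounded operators $B_i$ inside a rectangle, which either all act on the spins at given times or all act on the Fock spaces of given bonds. A strip of depth $w$ containing the rectangle defines an operator $W$ that replaces $M^w$. In either channel,
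\begin{equation}
\|W\|\leq\|M\|^w\prod_i\|B_i\| .
\label{chess}
\end{equation}
This is obvious if the $B_i$ act on the same space as $M$. Otherwise it is a chessboard estimate~\cite{fils}. The adjoint $W^\dagger$ is the reflected strip with each $B_i$ complex conjugated, together with a spin flip for a spatial reflection or an exchange of the labels $\pm$ for a temporal one. Thus $\Tr(WW^\dagger)^s$ is a trace in the other channel, with tensor products of norm $\|B_i\|^{2s}$ inserted. H\"older's inequality bounds it by $Z\prod\|B_i\|^{2s}$, and $s\to\infty$ gives Eq.~(\ref{chess}).

Let $n_1$ be an even integer near a large fixed multiple of $\ln N$, and take $n$ even with $n_1\leq n\leq N/8$. The $N$th powers of $\|\tilde M_n\|$ and $\|\tilde M^\Gamma_n\|$ are then bounded, and so is $Z$. Let $P$ be an even projection acting on a window of width $\lceil N/4\rceil$, and $P'$ its translate by $N/2$. Write $Z(B)=\Tr BM^n$. Keeping only the leading eigenvalue in the other channel gives $Z|_{2N}=Z^2$ and $Z\,Z(PP')=Z(P)^2$, up to $O(e^{-cN})$, and likewise with $\Gamma$ inserted. Let $z_\pm(B)$ be the even and odd parts of $Z(B)$, and $z_\pm=z_\pm(1)$. Subtracting the twisted from the untwisted identities, we obtain
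\begin{align}
z_-|_{2N}&=2z_+z_-+O(e^{-cN}),\label{double}\\
z_+\,z_-(PP')+z_-\,z_+(PP')&=2z_+(P)\,z_-(P)+O(e^{-cN}).\label{factor}
\end{align}
These relations are unaffected if $M$ is divided by its leading eigenvalue, as we do from now on.

Next take an insertion with $\prod\|B_i\|\leq1$, of width at most $3N/4$ and depth at most $N/16$. Place it on a torus of depth $n\approx N/8$ and width $N'\in[N,2N]$. Up to $O(e^{-cN})$, the trace equals the expectation value in $\Omega_{N'}$. To the same accuracy it equals the expectation value in $\tilde\Omega_n$, which does not depend on $N'$. Summing over doublings of $N$, we find an infinite volume limit, common to both channels, with
\begin{equation}
\langle\cdots\rangle_N=\langle\cdots\rangle_\infty+O(e^{-cN}).
\label{limit}
\end{equation}

Let $G(r,t)=\langle S^x_r(t)S^x_0(0)\rangle_\infty$ be the imaginary time correlation function in the rotated frame. Put $a_y=O_+(y)\Omega$ in the temporal channel and $a_y=T^+(y)\Omega$ in the spatial one. These vectors are odd and nonnegative, with norm at most one. The limit $G_n(y)$ of $\langle a_y,M^na_0\rangle$ is $G(y,n)$ in the first case and $G(n+1,y)$ in the second. The numbers $G_n(0)$ are the moments of a positive measure $\mu$. Let $\Lambda\leq\theta$ be the largest modulus on its support. Then $0\leq G_n(y)\leq\Lambda^n$, so $G$ decays exponentially in both arguments.

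Our first task is to show that $S^x$ couples to the lowest odd states. We start from the inequality
\begin{equation}
\Big|\Big\langle\prod_iS^{\alpha_i}(p_i)\prod_jS^{\alpha'_j}(p'_j)\Big\rangle\Big|\leq\sum_{i,j}G(p_i-p'_j),
\label{dom}
\end{equation}
for time ordered Cartesian components at any space-time points. It holds whenever the first product contains an odd number of $x$ and $y$ components.

To prove it we use the loop representation~\cite{an}. Write each spin as $(\boldsymbol\sigma_1+\boldsymbol\sigma_2)/2$ and insert the symmetrizer $(1+{\rm swap})/2$ on every site. In the rotated frame $-H$ is, up to a constant, a sum of projectors ${\cal P}$ onto $(\uparrow\downarrow+\downarrow\uparrow)/\sqrt2$ for pairs of spins $1/2$. Expanding in these projectors gives closed loops with a factor $\sigma^x$ at each turn. A loop has an even number of turns and hence trace $2$, so the weights define a probability measure. Inserted Pauli matrices multiply the weight of a loop by a number of modulus at most one. This number vanishes if the loop carries an odd number of inserted $\sigma^x$ and $\sigma^y$. Only configurations with a loop through some $p_i$ and some $p'_j$ can therefore contribute to the left side of Eq.~(\ref{dom}). The same rule shows that $G(p-p')$ is the probability of such a connection, averaged over the two copies at each point. This proves Eq.~(\ref{dom}) on every torus, and hence in the limit.

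It follows that every odd operator $V$ on a finite window, with $\|V\|\leq1$, obeys
\begin{equation}
\langle V\Omega,M^sV\Omega\rangle_\infty\leq\Lambda^s\qquad(s\ \text{even}).
\label{allV}
\end{equation}
It suffices to show that the limiting spectral measure of $V\Omega$ lies in $[-\Lambda,\Lambda]$. In the temporal channel $V$ is a polynomial in the spins, and Eq.~(\ref{dom}) bounds the moments by $C_V\Lambda^s$. In the spatial channel, first let $V$ be the odd part of a combination of Weyl operators, which are proportional to $e^{b^\dagger(f)}e^{-b(f)}$. Then $TVT$ is an exponential series of spin insertions on two sites. Summing Eq.~(\ref{dom}) over this series again gives $C_V\Lambda^s$. Such operators are strongly dense among the odd ones. By Eq.~(\ref{limit}) the limiting state on the window has a density matrix, so the statement about the support extends to every odd $V$.

Let $\Lambda_N$ be the largest modulus of an odd eigenvalue of $M_N$. We claim that
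\begin{equation}
\Lambda_N\to\Lambda>0 .
\label{conv}
\end{equation}
Clearly $\liminf\Lambda_N\geq\Lambda$. Also $\Lambda_N\geq c$, as we now check. The vector $O_+(0)\Omega$ has squared norm at least $1/2$ and bounded mean energy, so Jensen's inequality gives $G(0,t)\geq c$ for $|t|\leq1$. This settles the temporal channel. In the spatial channel the odd vector $\phi=\int_0^1b^\dagger_+(t)\Omega\,dt$ has $\|\phi\|^2\leq2$, because $b_+\Omega=T^-\Omega$. Moreover $\langle\phi,T\phi\rangle\to\int_0^1\!\int_0^1G(0,t-t')\,dt\,dt'\geq c$.

For the upper bound, let $\psi$ be a normalized odd eigenvector belonging to $\pm\Lambda_N$, with definite wave-vector. Let $\rho$ and $\sigma$ be the reduced density matrices of $\Omega$ and $\psi$ on a window of width $\lceil N/4\rceil$. Let $P$ project on the positive part of $\sigma-\rho$, and write $\rho(P)=\Tr\rho P$. Take $n\approx\sqrt N$ in Eq.~(\ref{factor}), where all terms are nonnegative. We have $z_+\geq1$ and
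\begin{align*}
z_-(PP')&\geq\Lambda_N^n[2\sigma(P)-1],\\
z_-(P)&\leq C\Lambda_N^{n-n_1}\leq N^\kappa\Lambda_N^n,\\
z_+(P)&\leq\rho(P)+C\theta^{n-n_1},
\end{align*}
for some constant $\kappa$. Therefore $2\sigma(P)-1\leq2N^\kappa\rho(P)+o(1)$. It follows that the trace distance $\sigma(P)-\rho(P)$ is at most $1-N^{-\kappa-1}$.

The fidelity $\|\sqrt\rho\sqrt\sigma\|_1$ is at least one minus the trace distance. By Uhlmann's theorem~\cite{uhlmann} there is then an operator $V$ on the complementary window with $\|V\|\leq1$ and $|\langle\psi,V\Omega\rangle|\geq N^{-\kappa-1}$. We may replace $V$ by its odd part. For even $s\approx\sqrt N$, Eqs.~(\ref{limit}) and (\ref{allV}) give
\[
N^{-2\kappa-2}\Lambda_N^s\leq\langle V\Omega,M^sV\Omega\rangle_N\leq\Lambda^s+O(e^{-cN}).
\]
Taking $s$th roots proves Eq.~(\ref{conv}). Thus $\Lambda=e^{-\Delta}$ in the temporal channel. In the spatial channel we define $\xi$ by $\Lambda=e^{-1/\xi}$.

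We now count states. Fix $\theta\Lambda<\Lambda''<\Lambda'<\Lambda$. Choose a smooth even function $0\leq\varphi\leq1$ that equals one for $|\lambda|\geq\Lambda'$ and zero for $|\lambda|\leq\Lambda''$. Let $\tau(N)$ be the trace of $\varphi(M_N)$ over the odd sector.

On $[0,1]$, the $s$th derivative of $x^{-n_1/2}\varphi(\sqrt x)$ is at most $C_sN^{\kappa}(\ln N)^s$, for a constant $\kappa$ independent of $s$. By Jackson's theorem this function is within $1/N$ of a polynomial $R$ of degree $\lfloor\sqrt N\rfloor$. The coefficients of $R$ are at most $C^{\sqrt N}$, by Chebyshev's bound for polynomials on an interval.

Equation~(\ref{double}) states that the odd traces of $M_{2N}^n$ and $(M_N\otimes M_N)^n$ agree up to $O(e^{-cN})$. Their odd traces of $\lambda^{n_1}R(\lambda^2)$ therefore agree up to an exponentially small error. Replacing this polynomial by $\varphi$ costs $O(1/N)$, because $Z$ is bounded at depth $n_1$. An odd eigenvalue of $M_N\otimes M_N$ is a product of an odd and an even eigenvalue of $M_N$. Its modulus is at most $\theta\Lambda_N<\Lambda''$ unless the even factor is the leading one. Hence
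\begin{equation}
\tau(2N)=2\tau(N)+O(1/N).
\label{count}
\end{equation}
Along $N=2^j$, the number of odd eigenvalues with $|\lambda|>\Lambda'$ is therefore at most $CN$.

Let $\hat a(q)=N^{-1/2}\sum_ye^{iqy}a_y$ for $q\in2\pi\mathbb Z/N$. By Eq.~(\ref{limit}), as $q_N\to q$ the spectral measures of $\hat a(q_N)$ converge weakly to a positive measure $m_q$ on $[-\Lambda,\Lambda]$, with moments
\begin{equation}
f_n(q)=\int\lambda^ndm_q(\lambda)=\sum_ye^{iqy}G_n(y).
\end{equation}
In the temporal channel $m_q$ is $S(k,\omega)\,d\omega$, with $q=k-\pi$ and $\lambda=e^{-\omega}$. In the spatial channel $q$ ranges over the real line. In both, Fourier inversion gives $\mu=\int m_q\,dq/2\pi$. The $f_n$ are analytic and bounded, uniformly in $n$, in a strip around the real axis.

Let $\nu(q)$ be the number of support points of $m_q$ with $|\lambda|>\Lambda'$. Such a number cannot increase in a weak limit, and different wave-vectors lie in orthogonal invariant subspaces. Equation~(\ref{count}) and Fatou's lemma give
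\begin{equation}
\int\nu(q)\,dq<\infty\qquad\text{for every }\Lambda'>\theta\Lambda .
\label{ae}
\end{equation}

We next show that these points form analytic bands at {\it every} $q$. This is a version of the theorem on separately meromorphic functions~\cite{kazaryan}, for which we give a direct proof. Call a bounded real set $E$ {\it thick} at $q_0$ if $\int_Edq/|q-q_0|=\infty$. We use the following fact~\cite{ransford}.

(H) Let subharmonic functions $u_n$ be uniformly bounded above near $q_0$, with $\limsup u_n\leq a$ on a set thick at $q_0$. Then for each $\epsilon>0$, $u_n\leq a+\epsilon$ on a complex neighborhood of $q_0$ for all large $n$.

Indeed, by the Brelot-Cartan theorem the upper regularization of $\limsup u_n$ is subharmonic and differs from it only on a polar set, which has zero length. A thick set is not thin in the sense of potential theory. The regularization is thus at most $a$ at $q_0$, and Hartogs' lemma gives (H).

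Consider the Hankel determinants, for even $n$ and real $q$,
\[
D_p=\det[f_{n+i+j}]_{i,j=0}^{p-1}=\frac1{p!}\int\prod_{i<j}(\lambda_i-\lambda_j)^2\prod_{i=1}^p\lambda_i^n\,dm_q(\lambda_i).
\]
As $n\to\infty$, $D_p^{1/n}$ tends to the supremum of $|\lambda_1\cdots\lambda_p|$ over $p$ distinct support points. Let $U_p$ be the upper regularization of $\limsup_n(np)^{-1}\ln|D_p|$ in the strip. It is subharmonic and nonpositive. By Eq.~(\ref{ae}), $\limsup_pU_p\leq\ln(\theta\Lambda)$ for almost every real $q$.

Fix any real $q_0$. By (H) there is a $p$ with $U_p<\ln\Lambda''$ near $q_0$, so that there $m_q$ has fewer than $p$ support points with $|\lambda|>\Lambda''$. These points miss at least one of $p$ disjoint subintervals of $\Lambda''<|\lambda|<\Lambda'$. Hence there are $s<s'<\Lambda'$, with $s>\Lambda''$, and a set $E$ thick at $q_0$ on which $m_q$ has no weight in $s<|\lambda|<s'$.

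There are polynomials $R_d$ of degree $d$, with coefficients at most $C^d$, that converge geometrically to $0$ on $|\lambda|\leq s$ and to $1$ on $s'\leq|\lambda|\leq1$ (Bernstein-Walsh theorem). The integrals $\int\lambda^iR_d\,dm_q$ are combinations of the $f_n$, so they are analytic in $q$. Apply (H) to $d^{-1}\ln|\cdot|$ of their increments in $d$. For $i\leq2p$ they then converge near $q_0$ to analytic functions $h_i(q)$. On $E$ these are the moments of the part of $m_q$ in $|\lambda|\geq s'$.

Let $p'$ be the largest number of atoms of that part for $q\in E$ in this neighborhood. Let $Q(q,\lambda)$ be the determinant with rows $(h_i,\dots,h_{i+p'})$, $0\leq i<p'$, and last row $(1,\lambda,\dots,\lambda^{p'})$. It is not identically zero, and for $q\in E$ it vanishes at all those atoms. Thus $\int\lambda^nQ\,dm_q=O(s^n)$ on $E$. By (H) the same integral is $O(s'^{\,n})$ for complex $q$ near $q_0$. Now
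\[
Q(q,\zeta)\int\frac{dm_q(\lambda)}{\zeta-\lambda}
=\text{polynomial in }\zeta+\sum_{n\geq0}\zeta^{-n-1}\int\lambda^nQ\,dm_q ,
\]
and the right side is analytic in $(q,\zeta)$ for $|\zeta|>s'$.

The Stieltjes transform of $m_q$ is therefore jointly meromorphic. Its poles are Puiseux series in $q-q_0$. They are real for real $q$ on both sides of $q_0$, which excludes fractional powers. The residues are then meromorphic in $q$ and bounded for real $q$, hence analytic. We conclude that near every point $(q_0,\lambda_0)$ with $|\lambda_0|>\theta\Lambda$,
\begin{equation}
dm_q(\lambda)=\sum_jZ_j(q)\,\delta[\lambda-\lambda_j(q)]\,d\lambda ,
\label{bands}
\end{equation}
a finite sum with analytic $\lambda_j$ and analytic $Z_j\geq0$, $Z_j\not\equiv0$. Letting $\theta\downarrow e^{-\gamma}$ in the temporal channel gives Eq.~(\ref{peaks}).

Two further facts hold in the spatial channel. First, for large $|q|$ the support of $m_q$ stays away from $\pm\Lambda$. To see this, take $q_i\to\pm\infty$ with disjoint unit neighborhoods. Equation~(\ref{ae}) and the Borel-Cantelli lemma give $\limsup_iU_1(q_i+q)\leq\ln\Lambda'$ for almost all $|q|<1$, and (H) applies at $q=0$. Second, no branch is constant at $\pm\Lambda$. By Eq.~(\ref{bands}), an atom at that value is either present throughout a punctured neighborhood of $q_0$ or absent throughout one. A constant branch would therefore extend over the whole line, contradicting Eq.~(\ref{ae}).

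We now locate the top of the spectrum. Since $G\geq0$, we have $|f_n(q)|\leq f_n(0)$. The support of $m_0$ thus reaches the modulus $\Lambda$, and by Eq.~(\ref{bands}) $m_0$ has an atom there. We claim that
\begin{equation}
\begin{aligned}
&m_q(\{-\Lambda\})=0\ \text{ for all }q&&\text{(spatial channel)},\\
&m_q(\{\Lambda\})=0\ \text{ for }e^{iq}\neq1&&\text{(temporal channel)}.
\end{aligned}
\label{pf}
\end{equation}
The proof is a Perron-Frobenius argument made uniform in $N$.

Suppose that one of these atoms is present, at $\varsigma\Lambda$ with $\varsigma=\pm1$. Projecting $\hat a(q_N)$ on shrinking spectral intervals around it gives odd unit vectors $\psi$ of wave-vector $q_N$, with $\langle|\psi|,\hat a(0)\rangle\geq|\langle\psi,\hat a(q_N)\rangle|\geq c$. Write $\psi=F|\psi|$ and
\[
\Phi(\eta,\eta')=1-\varsigma\,{\rm Re}\,[\overline{F(\eta)}F(\eta')]\in[0,2],
\]
where $\eta$ now denotes a configuration in either channel. For a kernel $X$, let $X\Phi$ denote the pointwise product. For each fixed odd $j$, Eq.~(\ref{conv}) gives
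\begin{equation}
0\leq\langle|\psi|,(M^j\Phi)|\psi|\rangle\leq\Lambda_N^j-\varsigma\langle\psi,M^j\psi\rangle\to0 .
\label{rigid}
\end{equation}

Let $u$ be $|\psi|$ restricted to the set where $|\psi|\geq\delta\,\hat a(0)$. It is translation invariant. Since $\|\hat a(0)\|\leq C$, a small fixed $\delta$ leaves $\langle u,\hat a(0)\rangle=\sqrt N\langle u,a_0\rangle\geq c$. Define
\[
w_y=\min(\sqrt N\,u,\ Ka_y).
\]
For a large fixed $K$ we still have $\langle w_0,a_0\rangle\geq c/2$. Indeed, let $a'_y$ be $a_y$ restricted to $\sqrt Nu>Ka_y$. Then $\|a'_y\|^2\leq\sqrt N\langle u,a_y\rangle/K\leq C/K$. The loss in overlap is at most the norm of $N^{-1/2}\sum_ya'_y$. Its square is at most $\sum_y\min(C/K,Ce^{-c|y|})$, which is small for large $K$.

Take $m$ odd. In the spatial channel set $X=T^+(0)T^mT^-(0)$, $j=m+2$, $e=0$ and $\zeta=-1$. In the temporal channel set $X=O_+(1)M^mO_-(0)$, $j=m$, $e=1$ and $\zeta=\cos q_N$. Replacing $M^m$ by the projector on $\Omega$, we find
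\begin{equation}
\langle w_e,(X\Phi)w_0\rangle=\langle a_0,w_0\rangle^2-\zeta\,|\langle a_0,Fw_0\rangle|^2+O(K^2\theta^m)\geq c_1>0
\label{lower}
\end{equation}
for a large fixed $m$. We show below that $X$ splits into nonnegative kernels $X'+X''$, with $\langle a_e,X''a_0\rangle$ as small as desired and $X'\leq CM^j$ pointwise, uniformly in $N$. Equation~(\ref{lower}) then gives $\langle w_e,(M^j\Phi)w_0\rangle\geq c$. The kernel $M^j\Phi$ is translation invariant, and
\[
\frac1N\sum_yw_{y+e}(\eta)\,w_y(\eta')\leq\frac K\delta\,u(\eta)\,u(\eta').
\]
Averaging over translations therefore contradicts Eq.~(\ref{rigid}).

The splitting rests on the fact that a unit of $S^z$ can always be carried along the chain by bond events. Entry by entry,
\begin{equation}
\sum_{\rm orders}\ \prod_{l=i}^{i'-1}[O_\pm(l)O_\mp(l+1)]\ \geq\ O_\pm(i)\,O_\mp(i').
\label{carry}
\end{equation}
This holds because every choice of relative orders of adjacent bonds occurs in the sum, and $O_+O_-+O_-O_+=2-(S^z)^2\geq1$. We also note that counting an event on a given bond at a given time amounts to inserting the bounded operator (\ref{bond}). By Eq.~(\ref{chess}), the densities of events and of pairs of events in $\langle a_e,Xa_0\rangle$ are bounded.

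In the spatial channel, let $X'$ contain the histories with no event within time $\epsilon$ of $t=0$ on the $m+3$ bonds involved. Then $\langle a_0,X''a_0\rangle\leq C(m+3)\epsilon$. In the empty time interval, replace the two inserted operators by one event on each of the $m+1$ inner bonds. Equation~(\ref{carry}) gives $T^{m+2}\geq(2\epsilon)^{m+1}X'/(m+1)!$.

In the temporal channel, consider the sites $|l|\leq\ell$. Let $X'$ contain the histories satisfying two conditions. The events touching these sites are separated by more than $\epsilon$ from each other and from the times $0$ and $m$. Also, at all times at least three of these spins are below $+1$.

If the second condition fails, then either the initial magnetization of the block is at least $\ell$, or its two boundary bonds carry at least $\ell-3$ events. The first possibility has weight $O(\ell^{-1/2})$, since the magnetization in $\Omega$ has mean zero and, by the spatial gap, variance $O(\ell)$. The second has weight $O(m/\ell)$. Failure of the first condition has weight $O(\ell^2m\epsilon)$. So $X''$ is small if we choose first $\ell$ and then $\epsilon$.

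Given a history in $X'$, raise one spin of the block by one unit at every time, starting at site $0$ and ending at site $1$. Between consecutive events, use Eq.~(\ref{carry}) to move the extra unit to a spin that is below $+1$ and untouched by the next event. The old events keep their weights. We obtain histories of $M^m$ with the same end configurations, whose total weight is at least a fixed multiple of the original one. Each arises in a bounded number of ways, since the block contains a bounded number of events. Hence $X'\leq CM^m$, and Eq.~(\ref{pf}) is proved.

In both channels, then, $m_0$ has an atom at $+\Lambda$, and no branch has constant modulus $\Lambda$. Only finitely many branches reach that modulus. Near its point of contact $q_j$, each has
\[
|\lambda_j(q)|=\Lambda\exp[-b_j(q-q_j)^{2m_j}+\cdots],\qquad b_j>0 .
\]
Positivity of $G$ forces every $m_j$ to equal one, as we now show. Suppose that the largest of them is $m\geq2$ and occurs at $q_0$. We take $q_0=0$ if it occurs there. Let $\chi$ be a smooth function with small support, $\chi(0)=1$ and nonnegative Fourier transform. For even $n$ put
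\[
I_n(q_0,y)=\Lambda^{-n}\int\chi(q-q_0)f_n(q)\,e^{-i(q-q_0)y}\,dq .
\]
Writing this as a convolution with $G_n\geq0$ shows that $|I_n(q_0,y)|\leq I_n(0,y)$.

Take $y=\lfloor xn^{1/2m}\rfloor$ with $x\neq0$. A branch with $m_j<m$ contributes less than any power of $1/n$, since each integration by parts gains a factor $n^{1/2m_j}/|y|$. Among the branches at $q_0$ with $m_j=m$, let $2l$ be the lowest order of vanishing of $Z_j$. Rescaling $q-q_0=pn^{-1/2m}$ gives
\[
n^{(2l+1)/2m}I_n(q_0,y)\to\hat h(x),\qquad h(p)=p^{2l}\sum_jc_j\,e^{-b_jp^{2m}},
\]
with all $c_j\geq0$ and not all zero. If $q_0\neq0$, then $I_n(0,y)$ decays faster than any power, so $\hat h=0$, which is false. If $q_0=0$, then $\hat h\geq0$, which requires $h(0)>0$ and $h''(0)<0$. But $h(0)=0$ for $l\geq1$, and $h''(0)=0$ for $l=0$. Thus all $m_j=1$. In the temporal channel this completes the proof of (II), with $v_j^2=2\Delta b_j$.

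In the spatial channel we have $G(n+1,0)=\int f_n(q)\,dq/2\pi$. Outside small neighborhoods of the contact points, the spectrum lies in $|\lambda|\leq\Lambda-\epsilon$ and has finite total weight. By Laplace's method, each branch touching $\pm\Lambda$ contributes
\[
(\pm\Lambda)^n\Big[\frac{Z_j(q_j)}{\sqrt{4\pi b_jn}}+O(n^{-3/2})\Big].
\]
By Eq.~(\ref{pf}), $Z_j(q_j)=0$ for the branches at $-\Lambda$. At least one branch at $+\Lambda$ has $Z_j(0)>0$. This is Eq.~(\ref{oz}), with $A=\Lambda^{-1}\sum_jZ_j(q_j)/\sqrt{4\pi b_j}>0$.

Summing over distances, with $q=k-\pi$,
\begin{equation}
S(k)=G(0,0)+\int d\mu(\lambda)\Big[\frac1{e^{iq}-\lambda}+\frac1{e^{-iq}-\lambda}\Big].
\end{equation}
Since the maxima are nondegenerate, near $\Lambda$ the measure $\mu$ has density $h(\Lambda-\lambda)/\sqrt{\Lambda-\lambda}$, with $h$ analytic. For small $w=e^{\pm iq}-\Lambda$, the integral $\int_0^\epsilon h(x)\,dx/[\sqrt x\,(x+w)]$ equals $\pi h(-w)/\sqrt w$ plus an analytic function. This gives Eq.~(\ref{sing}). The value of $g$ at the branch point follows by summing Eq.~(\ref{oz}), and (I) is proved.

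We finally consider easy-plane anisotropy, $D>0$. Between events each site now carries a factor $e^{-tD(S^z)^2}$. This is diagonal, positive and invariant under spin flip, so it preserves the properties of $T$ and changes the weights in the splitting of $X$ by bounded factors. On the symmetric states of two spins $1/2$ we have $-D(S^z)^2=D({\cal P}-1)$, with the same projector ${\cal P}$ as before. The loop representation and Eq.~(\ref{dom}) therefore hold unchanged. No other step used isotropy.

Hence (I) and (II) hold for the transverse structure function at every $D\geq0$ for which Eq.~(\ref{input}) holds. The required analog of Eq.~(\ref{purity}) has been established for $0\leq D\leq5\times10^{-9}$~\cite{tasaki} and for $|D-1/4|\leq10^{-6}$~\cite{rs}. For the NENP value $D=0.18$ our results are conditional on the same finite-size criterion, which we have not checked.

Several predictions tested in Ref.~\cite{sa} remain unproved. We have not shown that only one branch passes through $(\pi,\Delta)$, that $\gamma=\Delta$, or that the continuum near $k=0$ has the NL$\sigma$ model line shape. The longitudinal structure function for $D\neq0$ is not covered. The argument also gives no numerical values for $A$, $\xi$ or $v_j$. It does show that the SRL singularity is exact for $s=1$, and Eq.~(\ref{sing}) defines its amplitude $g$ without reference to a fit or to the large-$s$ limit.

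\end{document}
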